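\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\reg}{reg}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{theoremstar}{Theorem 1$^*$}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\baselineskip=15pt

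\title[On torsion zero-cycles]{On torsion zero-cycles of $p$-adic varieties with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth projective scheme $\cX$ of any dimension over the integers of a $p$-adic field, we show that the torsion of $CH_1(\cX)$ is the sum of a finite group and finitely many copies of $\Q_p/\Z_p$. It follows that $CH_0(X)[n]$ is finite for every $n$ when $X$ is an abelian variety or a product of curves with good reduction. This answers a question of Colliot-Th\'el\`ene for these varieties. We also show that the Somekawa $K$-group of three or more Jacobians of curves with good reduction has finite torsion.
\end{abstract}

\maketitle

\section{Introduction}

Little is known about torsion in the Chow groups of varieties over local fields once the codimension exceeds two. Let $K$ be a finite extension of $\Q_p$ and let $X$ be a smooth projective variety over $K$. A basic question of Colliot-Th\'el\`ene (cf.\ \cite{CT1}, \cite{CT2}) asks whether the group
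$$CH_0(X)[n]$$
of zero-cycle classes killed by $n$ is finite for every $n\geq 1$.

For surfaces the answer is yes \cite{CTSS}, by Bloch's method \cite{B} and the Merkurjev--Suslin theorem \cite{MS}. The full torsion subgroup of a surface is finite when $H^2(X,\cO_X)=0$ (cf.\ \cite{CTR}), but can be infinite in general \cite{AS}, \cite{A}. Its $p$-primary part is governed by the $p$-adic regulator on $K_1$ \cite{SS2}. Beyond codimension two even the $n$-torsion can be infinite, as happens for one-cycles on a product of four elliptic curves \cite{RoS}. For zero-cycles in higher dimension there are the results of Saito and Sato \cite{SS1} (see also \cite{KEW}), which concern coefficients prime to $p$. At the prime $p$, the work on products of curves and abelian varieties in \cite{RS}, \cite{G} concerns the quotients $CH_0(X)/n$.

We study torsion at all primes and in all dimensions, assuming good reduction. Let $\cO$ be the ring of integers of $K$, with residue field $k$. Throughout, $\cX$ is a smooth projective $\cO$-scheme with geometrically connected fibers $X/K$ and $Y/k$ of dimension $d\geq1$. Cycles of Krull dimension one on $\cX$ fit in the localization sequence
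\begin{equation}\label{loc}
CH_1(Y)\to CH_1(\cX)\to CH_0(X)\to 0 .
\end{equation}
We write $\rho$ for the geometric Picard number of $X$. The main result is

\begin{theorem}\label{main}
There is a finite group $F$ such that
$$CH_1(\cX)_{\tors}\simeq F\oplus(\Q_p/\Z_p)^s,\qquad s\leq [K:\Q_p]\,\big(h^{1,1}(X)+h^{0,2}(X)-\rho\big).$$
\end{theorem}

Let $I\subset CH_1(\cX)$ be the image of $CH_1(Y)$. Then \eqref{loc} gives an exact sequence
\begin{equation}\label{torsseq}
CH_1(\cX)_{\tors}\to CH_0(X)_{\tors}\to I\otimes\Q/\Z .
\end{equation}
The last group has finite $n$-torsion when $I$ has finite rank. We obtain

\begin{corollary}\label{cor:rank}
If $CH_1(Y)\otimes\Q$ is finite-dimensional, then $CH_0(X)[n]$ is finite for every $n\geq1$.
\end{corollary}

In the case of good reduction, Colliot-Th\'el\`ene's question is thus reduced to a weak form of Bass's conjecture over the finite field $k$. The hypothesis follows from the condition
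\begin{equation}\tag{N}\label{N}
\text{\it every numerically trivial class in $CH_1(Y)$ is torsion.}
\end{equation}
By Soul\'e's theorem \cite{So}, condition \eqref{N} holds for curves, abelian varieties and smooth diagonal hypersurfaces over finite fields, as well as for their products. Hence

\begin{corollary}\label{cor:abelian}
Let $X$ be an abelian variety with good reduction, or a product of curves with good reduction. Then $CH_0(X)[n]$ is finite for every $n\geq 1$.
\end{corollary}

We know of no earlier result of this kind for $p\mid n$ and $d\geq3$.

The divisible part in Theorem \ref{main} is controlled by the second homology of $X$, and this leads to cases where the whole torsion is finite. Suppose that $\cX=\cX_1\times\cdots\times\cX_r$ and that each factor has a section. Let $\epsilon_i$ be the endomorphism of $\cX$ contracting the $i$th factor to its section. The idempotent
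$$e=(1-\epsilon_{1*})\cdots(1-\epsilon_{r*})$$
cuts out a complement in $CH_0(X)$ to the cycles coming from products of fewer factors.

\begin{theorem}\label{finite}
Assume that $Y$ satisfies \eqref{N}.
\begin{enumerate}[label=(\roman*)]
\item If $H^2(X,\cO_X)=0$, then $CH_0(X)_{\tors}$ is finite.
\item If $\cX$ is a product as above with $r\geq3$, then $e\,CH_0(X)$ has finite torsion.
\end{enumerate}
\end{theorem}

Part (i) applies for instance to every hypersurface of dimension at least three whose reduction is smooth and diagonal. Part (ii) says that, up to a finite group, torsion on a product comes from the products of two factors. For pointed curves, $e\,CH_0(X)$ is the Somekawa $K$-group of the Jacobians \cite{RS}, and we conclude

\begin{corollary}\label{cor:somekawa}
Let $J_1,\ldots,J_r$ be the Jacobians of pointed curves with good reduction, with $r\geq3$. The group $K(K;J_1,\ldots,J_r)$ has finite torsion.
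\end{corollary}

This is a counterpart of Sivitskii's theorem \cite{Si} that the Milnor groups $K^M_r(K)$ are uniquely divisible for $r\geq3$. Varieties with bad reduction are not treated in this paper.

\medskip

In Section \ref{sec:curves} we present $CH_1(\cX)$ by smooth relative curves, and prove finite generation for the $\ell$-adic version of this presentation. Up to a finite group, torsion cycles then come from Galois cohomology classes with coefficients in $H_2(\overline S)$, for smooth surfaces $S$ mapping to $X$. The degree of $S$ is unbounded, so the real task is to show that its vanishing homology contributes nothing.

This is done in Section \ref{sec:vanishing}. We place $S$ in a threefold and add $2m$ hypersurfaces to it. A class surviving on the union produces a solution of $m^2$ equations on $p$-adic periods, in $O(m)$ unknowns. Such solutions are excluded by comparing the $p$-adic and complex period maps, in the manner of Lawrence and Venkatesh \cite{LV}. The union is still a surface, so the Merkurjev--Suslin theorem applies to it. In Section \ref{sec:torsion} we deduce a more precise form of Theorem \ref{main}, stated there as Theorem 1$^*$, and both theorems follow.

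\section{Zero-cycles and smooth relative curves}\label{sec:curves}

Calligraphic letters denote $\cO$-schemes, the corresponding roman letters their generic fibers, and a bar the base change to $\overline K$. We write $K_j$ for the unramified extension of $K$ of degree $j$.

We use two forms of Bertini's theorem on the special fiber. Over $k$, there are hypersurfaces transverse to the strata of a given simple normal crossing divisor, with prescribed transverse $1$-jets at finitely many closed points \cite[Theorems 1.2, 1.3]{P}. Over an infinite field, a finite curvilinear subscheme of a smooth projective variety lies on a smooth complete intersection curve, and a nodal curve lies on a smooth complete intersection surface, with all intermediate intersections smooth \cite[Theorem 7]{AK}. If the subscheme is the special fiber of a flat $\cO$-subscheme, equations of large degree lift to equations of the latter, and the lifted intersection is smooth over $\cO$.

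\subsection{The groups $A$ and $A_\ell$}

A {\it curve over $\cX$} is a smooth projective $\cO$-scheme $\cC$ of relative dimension one, not necessarily connected, with an $\cO$-morphism $f:\cC\to\cX$. We have $\Pic\cC=\Pic C$. The subgroup $\Pic^0C$ is the product of a finite group and a finitely generated $\Z_p$-module. For a prime $\ell$, let $\Pic_\ell C=\varprojlim \Pic C/\ell^j$.

A finite set of closed points of a generic fiber is called {\it \'etale} if its closure is \'etale over $\cO$. An \'etale set in $C$ is called {\it generating} if its points generate $\Pic(\cC\otimes\cO/p^3)$.

\begin{lemma}\label{lem:curve}
Fix a finite set of closed points of $\cC_k$.
\begin{enumerate}[label=(\roman*)]
\item Every class in $\Pic C$ is represented by a divisor with \'etale support whose closure avoids this set. There is also a generating set avoiding it.
\item The points of a generating set span $\Pic_\ell C$ over $\Z_\ell$, for every $\ell$.
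\end{enumerate}
\end{lemma}

\begin{proof}
We may take $\cC$ connected. By Weil's estimates, the number of closed points of $\cC_k$ in a divisor class tends to infinity with the degree. Sections of line bundles of large degree lift to $\cC$, and $\Pic(\cC\otimes\cO/p^3)$ is finitely generated. This gives (i). The kernel of $\Pic\cC\to\Pic(\cC\otimes\cO/p^3)$ is $\exp(p^3H^1(\cO_\cC))$, which lies in $\ell\Pic C$ for every $\ell$. Nakayama's lemma gives (ii).
\end{proof}

Let $Z(C)$ be the free abelian group on the \'etale points of $C$, and set
$$R(C)=\ker\big(Z(C)\to\Pic C\big),\qquad R_\ell(C)=\ker\big(Z(C)\otimes\Z_\ell\to\Pic_\ell C\big).$$
Let $Z^{\rm ur}(X)$ be the free abelian group on the closed points of $X$ whose residue field is unramified over $K$.

\begin{definition}
With the sums running over all curves over $\cX$, we set
$$A(\cX)=Z^{\rm ur}(X)\Big/\sum f_*R(C),\qquad A_\ell(\cX)=\big(Z^{\rm ur}(X)\otimes\Z_\ell\big)\Big/\sum f_*R_\ell(C).$$
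\end{definition}

These groups are defined and covariant for all smooth projective $\cO$-schemes. They admit restriction and norm maps for finite unramified extensions of $K$. A curve over $\cX$ induces maps $\Pic C\to A(\cX)$ and $\Pic_\ell C\to A_\ell(\cX)$. Taking closures defines a map $A(\cX)\to CH_1(\cX)$.

\subsection{Comparison with the Chow group}

The proof of the next statement smooths cycles by means of Chern classes, an idea going back to Kleiman \cite{Kl} (see also \cite{KV}).

\begin{proposition}\label{prop:compare}
The map $A(\cX)\to CH_1(\cX)$ is surjective, and its kernel is torsion.
\end{proposition}

\begin{proof}
An integral curve $E\subset Y$ lies on an integral two-dimensional subscheme of $\cX$ which is smooth over $\cO$ at the generic point of $E$. On its normalization, choose a function of order one along $E$ and of order zero along the other vertical components. This shows that horizontal cycles generate $CH_1(\cX)$.

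Let $x\in X$ be a closed point. The ring of integers of $K(x)$ is monogenic over $\cO$, so its spectrum embeds in $\cX\times\PP^1$ with curvilinear special fiber. By Bertini, it lies on a smooth curve after a finite unramified extension, whose degree can be taken to be a power of any given prime. On this curve it is equivalent to a divisor with \'etale support. Taking norms from two extensions of coprime degrees gives the surjectivity.

For the kernel, we may pass to the limit over finite unramified extensions. Thus $\cO$ is now strictly henselian, and $Z^{\rm ur}(X)$ is generated by sections. Closed points have trivial class in $K_0(\cX)$, so structure sheaves define a map $CH_1(\cX)\to K_0(\cX)$. It suffices to construct a homomorphism
\begin{equation}\label{sd}
\sigma:K_0(\cX)\to A(\cX)\quad\text{with}\quad \sigma(\cO_x)=d!\,[x]\ \text{ for every section } x .
\end{equation}

Let $\cV$ be smooth and projective of relative dimension $v$, and let $L_1,\ldots,L_v$ be very ample. General sections cut out an \'etale cycle, whose class in $A(\cV)$ we denote by $\langle L_1\cdots L_v\rangle$. Any $v-1$ of the sections cut out a smooth curve, and the class is the image of the remaining line bundle on this curve. Changing the sections one at a time, we see that the class is well defined and additive in each $L_i$. We obtain a linear map
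$$\langle\ \rangle:\mathrm{Sym}^v\Pic\cV\to A(\cV).$$
The same description shows that $\langle\cO(\mathcal D)\cdot b\rangle$ is the pushforward of $\langle b|_{\mathcal D}\rangle$ when $\mathcal D$ is a smooth relative divisor. Applying this to preimages of general very ample divisors gives two projection formulas. For a blowup $\beta$ along a smooth center,
$$\beta_*\langle\beta^*b\rangle=\langle b\rangle .$$
For $\pi:\PP(E)\to\cV$ with $E$ of rank $r$ and $\xi=\cO(1)$,
$$\pi_*\langle\xi^{r-1}\pi^*b\rangle=\langle b\rangle,\qquad \pi_*\langle\xi^{j}\pi^*b\rangle=0\quad(j<r-1).$$

Suppose $E$ has a full flag with quotients $L_1,\ldots,L_r$. The corresponding chain of projective subbundles shows that $\langle\ \rangle$ vanishes on all multiples of $\prod(\xi-L_i)$. Hence
$$\pi_*\langle\xi^{r-1+j}\pi^*b\rangle=\langle h_j(L_1,\ldots,L_r)\,b\rangle ,$$
where $h_j$ is the complete symmetric polynomial. The left side does not involve the flag, and $b$ is arbitrary. So $\langle P(L_1,\ldots,L_r)\,b\rangle$ is independent of the flag for every symmetric polynomial $P$.

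For a vector bundle $E$ on $\cX$, choose a tower of projective bundles $\pi:\cV\to\cX$ on which $E$ has a full flag. Let $\eta$ be the product of the classes $\xi^{r-1}$ over the stages of the tower, and set
$$\sigma(E)=\pi_*\Big\langle\eta\cdot\sum L_i^d\Big\rangle .$$
Passing to the fiber product of two towers shows that this is independent of choices. It is therefore additive in exact sequences, and it satisfies $\beta_*\sigma\beta^*=\sigma$. On the blowup of a section $x$, with exceptional divisor $\mathcal E$, we have
$$\beta^*[\cO_x]=(1-\cO(-\mathcal E))(1-\cO(\mathcal E))^{d-1}.$$
Applying $\sigma$ gives $d!\,\langle\mathcal E\cdot(-\mathcal E)^{d-1}\rangle$, which is $d!$ times a section of $\mathcal E$. This proves \eqref{sd}.
\end{proof}

\subsection{Finite generation}

We first adapt the degree reduction used by Deligne over finite fields (cf.\ \cite{EK}).

\begin{lemma}\label{lem:degree}
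The group $A(\cX)$ is generated by points of bounded degree.
\end{lemma}

\begin{proof}
Let $x$ be an unramified closed point of degree $n$. We lift it to an \'etale point of degree $n$ on $X\times\PP^1$, in a fixed projective embedding. The ideal of its reduction is $n$-regular. Over $\overline k$, we can therefore cut out a smooth curve through the reduction by hypersurfaces of degree $n+1$, and such hypersurfaces lift to hypersurfaces through the point.

At each step the bad hypersurfaces lie on a dual variety. Its degree is bounded by Chern numbers of the bundle of $1$-jets of $\cO(n+1)$, hence by a polynomial in $n$. A nonzero polynomial of degree less than $Q$ does not vanish at all $\mathbb F_Q$-points. The genus $g$ of the curve is also polynomial in $n$. Thus for a constant $c$ and every $j\geq c\log(n+1)$, we find a smooth curve $\cC$ through $x$ over the integers of $K_j$, and the residue field of $K_j$ has $Q\geq16g^2$ elements.

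We claim that $C(K_j)$ generates $\Pic C$. If the rational points of the special fiber did not generate its Picard group, some character nontrivial on $\Pic^0$ would be trivial on all of them. Weil's estimates would give
$$Q+1-2g\sqrt Q\leq(2g-2)\sqrt Q,$$
which is false. The special fiber also has more than $2g-2$ rational points, so $g$ of them form a nonspecial divisor. The map $\cC^g\to\Pic^g$ is \'etale at this point. By Hensel's lemma, every class with trivial reduction has the form $\sum(P_i'-P_i)$ with $P_i,P_i'\in C(K_j)$. The claim follows.

Taking norms, $j[x]$ is a combination of points of degree at most $j$. The same holds with $j+1$ in place of $j$. For large $n$, then, $[x]$ is a combination of points of degree less than $n$.
\end{proof}

\begin{proposition}\label{prop:fg}
The $\Z_\ell$-module $A_\ell(\cX)$ is finitely generated for every $\ell$, and torsion-free for almost every $\ell$.
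\end{proposition}

\begin{proof}
We show by induction on $d$ that there is one curve over $\cX$ for which $\Pic_\ell C\to A_\ell(\cX)$ is onto for all $\ell$. For $d=1$ this follows from Lemma \ref{lem:degree}.

Let $d\geq2$. By Lemma \ref{lem:degree} and the compactness of $X(K_j)$, it suffices to treat the points in a neighborhood of a given $x\in X(K_j)$. Working over $K_j$, choose a smooth complete intersection curve $\cC$ through $x$ and a generating set $\Sigma\subset C$. Choose a smooth hypersurface section $\cH$ of $\cX$ which contains $\Sigma$ and is transverse to $\cC$ along its closure.

If $x'\equiv x$ modulo $p^3$, changing the equations of $\cC$ by multiples of $p^3$ gives a smooth curve $\cC'$ through $x'$. By Hensel's lemma, $C'\cap H$ contains a set congruent to $\Sigma$ modulo $p^3$, which is again generating. By Lemma \ref{lem:curve}, the class of $x'$ lies in the image of $A_\ell(\cH)$. This completes the induction.

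Now take finitely many divisors with \'etale support generating $\Pic C/\Pic^0C$. Their images in $X$ lift to an \'etale set in some $X\times\PP^M$, which lies on a connected curve $\cC''$ over $\cX$. The kernel of the degree map $A_\ell(\cX)\to\Z_\ell$ is then a quotient of the pro-$\ell$ part of $\Pic^0C\oplus\Pic^0C''$. This part is zero for almost all $\ell$.
\end{proof}

\section{The vanishing homology of a surface section}\label{sec:vanishing}

For a proper $K$-scheme $Z$, let $H_i(\overline Z)$ be the dual of $H^i(\overline Z,\Q_p)$. We recall the facts we need from $p$-adic Hodge theory.

For a de Rham representation $E$, write $E^{\dR}=D_{\dR}(E)$. The Bloch--Kato exponential \cite[\S3]{BK} is a functorial $\Q_p$-linear map
\begin{equation}\label{exp}
\exp:E^{\dR}\to H^1(K,E)\quad\text{with kernel}\quad F^0+D_{\rm cris}(E)^{\varphi=1}.
\end{equation}
If $E$ is crystalline and pure of nonzero weight, it identifies $E^{\dR}/F^0$ with $H^1_f(K,E)$. In particular, $H^1_f$ is exact on such representations.

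The cohomology of the complement of a relative simple normal crossing divisor in a smooth projective $\cO$-scheme is crystalline, and $D_{\rm cris}$ is the logarithmic crystalline cohomology of the special fiber \cite{F}. In a family, the Gauss--Manin connection identifies these Frobenius modules at nearby points (cf.\ \cite{BeO}, \cite{Ka}, and \cite[\S3]{LV}).

Let $\cT$ be a smooth projective $\cO$-scheme with geometrically connected fibers of dimension three, and let $\cS\subset\cT$ be a smooth very ample relative divisor. We set
$$V=\ker\big(H_2(\overline S)\to H_2(\overline T)\big).$$
The goal of this section is

\begin{proposition}\label{prop:key}
After any sufficiently large finite unramified extension of $K$, there is a union $\cW\supset\cS$ of smooth very ample relative divisors in $\cT$, such that $W$ has simple normal crossings and the map
$$H^1_f(K,V)\to H^1\big(K,H_2(\overline W)\big)$$
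is zero.
\end{proposition}

Different components of $\cW$ will have the same special fiber.

\subsection{Monodromy preliminaries}

In this subsection we work over $\mathbb C$, with rational singular homology. Let $H,H'$ be members of a sufficiently ample linear system on $T$, such that $B=S\cup H\cup H'$ has simple normal crossings. The iterated Mayer--Vietoris boundary assigns to $u\in H_2(B)$ a combination of triple points
$$\partial u=\sum u_y\,y,\qquad y\in S\cap H\cap H'.$$

Move $H'$ along a path to a general point of the dual variety of the curve $S\cap H$. Two triple points $y,y'$ collide. Just before the collision, the part of $B$ in a small ball consists of three contractible pieces, which meet pairwise in contractible sets and have only $y,y'$ in common. It has the homotopy type of a $2$-sphere. Transporting back along the path gives a {\it vanishing cycle}
$$\delta\in H_2(B),\qquad\partial\delta=y-y'.$$
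The corresponding monodromy $r_\delta$ changes every class by a multiple of $\delta$, and it exchanges $y$ and $y'$. Applying $\partial$ determines the multiple:
\begin{equation}\label{PL}
r_\delta(u)=u-(u_y-u_{y'})\,\delta .
\end{equation}
Since the degeneration is local, \eqref{PL} remains valid when further transverse components are added to $B$. If $\partial\delta=\partial\delta'=y-y'$, then
\begin{equation}\label{transv}
r_\delta r_{\delta'}(u)=u+(u_y-u_{y'})(\delta-\delta').
\end{equation}

\begin{lemma}\label{lem:monodromy}
Let $x\neq x'$ be triple points. The image of $V$ in $H_2(B)$ lies in the span of the differences $\delta-\delta'$ of vanishing cycles with $\partial\delta=\partial\delta'=x-x'$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the set of all vanishing cycles, and let $\Lambda$ be the span in the statement. The $r_\delta$ preserve $\Delta$ and act trivially on $\ker\partial$. By the uniform position theorem, they induce the full symmetric group on the triple points. So $\Lambda$ does not depend on $(x,x')$, and modulo $\Lambda$ there is exactly one vanishing cycle $\delta_{yy'}$ for each ordered pair. Formula \eqref{PL} gives $\delta_{yy'}+\delta_{y'y''}\equiv\delta_{yy''}$. Hence
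$$\Lambda=\mathrm{span}(\Delta)\cap\ker\partial .$$
As $\partial$ vanishes on $V$, it is enough to show that $V$ maps to $\mathrm{span}(\Delta)$.

The dual variety of $S\cap H$ is irreducible. Therefore $\Delta$ is a single orbit under the monodromy of $H'$. By Zariski's theorem, this monodromy is generated by loops in a pencil transverse to the union of the duals of $T$, $S$, $H$ and $S\cap H$. Such a pencil stays transverse when $S$ and $H$ are moved slightly. Thus $\Delta$ is locally constant on the space of all normal crossing triples $(S,H,H')$. Now $V$ is spanned by the ordinary vanishing spheres of $S$, which are all conjugate under monodromy. So it suffices to treat one sphere, for one triple.

Take $S$ close to a surface with a node, and $H,H'$ through the node. For suitable tangent planes, and after rescaling, the triple is locally a small perturbation of
$$S=\{z_1^2+z_2^2+z_3^2=1\},\qquad H=\{z_1=0\},\qquad H'=\{z_2=0\}.$$
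The vanishing sphere is the real unit sphere. It is the sum of the boundaries of the four quarters into which the two planes cut the real ball. Move the planes to $z_1=c$ and $z_2=c$, with $c$ increasing from $0$ to $1/\sqrt2$. The quarter $z_1,z_2\geq c$ shrinks to a point, at which $H'$ becomes simply tangent to $S\cap H$, and there is no earlier degeneration. Its boundary therefore lies in $\Delta$. The same holds for the other three quarters.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

\subsubsection{The configuration}
After a finite unramified extension, we find $\cH,\cH'$ in a sufficiently ample linear system, such that $\cS\cup\cH\cup\cH'$ has relative simple normal crossings and two $K$-rational triple points $x,x'$. From now on $K$ is fixed. Choose a generating set of the curve $\cH\cap\cH'$ whose closure avoids $\cS$. Choose a smooth hypersurface section $\mathcal G$ containing this set, such that $\cS\cup\mathcal G\cup\cH\cup\cH'$ has relative simple normal crossings.

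Let $m$ be a large integer. We consider tuples
$$t=(H_1,\ldots,H_m,H'_1,\ldots,H'_m)$$
in the same linear system for which
$$W_t=S\cup G\cup\bigcup H_i\cup\bigcup H_j'$$
has simple normal crossings. They form a smooth geometrically connected variety $\mathsf B$. Fix $b\in\mathsf B(K)$ with $\cH_i\equiv\cH$ and $\cH'_j\equiv\cH'$ modulo $p^3$ for all $i,j$. We let $t$ vary in a small $p$-adic polydisc $\mathsf D$ around $b$, and will find $W$ among the $W_t$.

For a divisor $B\subset T$, set
$$E(B)=\ker\big(H_2(\overline B)\to H_2(\overline T)\big)=\mathrm{coker}\big(H^3(\overline T)\to H^3(\overline T\setminus\overline B)\big)(3).$$
Thus $E(S)=V$. We abbreviate
\begin{gather*}
E_i=E(S\cup G\cup H_i),\qquad E'_j=E(S\cup G\cup H'_j),\\
E_{ij}=E(S\cup G\cup H_i\cup H'_j).
\end{gather*}
Each of these divisors has relative simple normal crossings over $\cO$, so the representations are crystalline.

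Let $C_{ij}=H_i\cap H'_j$ and $C^\circ_{ij}=C_{ij}\setminus(S\cup G)$. Since $T\setminus(S\cup G)$ is affine, the Mayer--Vietoris and Gysin sequences give an exact sequence
\begin{equation}\label{MV}
E_i\oplus E'_j\to E_{ij}\to H^1(\overline C{}^\circ_{ij})(1)\to0 .
\end{equation}
The points $x,x'$ deform to rational points of $C_{ij}\cap S$, which we denote by the same letters. Let $\lambda:E_{ij}\to\Q_p$ be the residue at $x$ minus the residue at $x'$. It vanishes on $E_i$ and $E'_j$. Up to sign, its Betti realization is $u\mapsto u_x-u_{x'}$.

Set
$$F_{ij}=F^0E_{ij}^{\dR},\qquad P_{ij}=D_{\rm cris}(E_{ij})^{\varphi=1}.$$
We claim that for every $t\in\mathsf D$ and all $i,j$,
\begin{equation}\label{gamma}
\text{there is }\gamma\in P_{ij}\cap\big(F_{ij}+E_i^{\dR}+E_j'^{\,\dR}\big)\text{ with }\lambda(\gamma)=1 .
\end{equation}
Indeed, $C_{ij}\cap G$ contains a generating set, by the congruences modulo $p^3$. So $x-x'$ is a $\Z_p$-combination of its points in $\Pic_pC_{ij}$. By the Kummer and Gysin sequences, $H^1(\overline C{}^\circ_{ij})(1)$ has a Galois-invariant class with residues $1$ and $-1$ at $x$ and $x'$. This class is $\varphi$-invariant and lies in $F^0$. Now $D_{\rm cris}(E_{ij})$ splits according to weights. Its weight zero part comes from the triple points, so Frobenius has finite order on it. The class therefore lifts to $P_{ij}$, and \eqref{gamma} follows from \eqref{MV} by strictness of the Hodge filtration.

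\subsubsection{The period map}
Over $\mathsf D$, the Gauss--Manin connection identifies $E_i^{\dR}$, $E_j'^{\,\dR}$ and $E_{ij}^{\dR}$ with their fibers at $b$. The maps between these spaces, the maps from $V^{\dR}$, the forms $\lambda$ and the subspaces $P_{ij}$ all become constant. Only the $F_{ij}$ vary. They define a $K$-analytic period map
$$\Phi:\mathsf D\to\prod_{i,j}\mathrm{Gr}\big(E_{ij}^{\dR}\big).$$
Let $\mathsf Z$ be the Zariski closure of its image over $K$.

We now argue as in \cite[\S3]{LV}. For an embedding $K\subset\mathbb C$, the complex period map near $b$ is given by the same power series as $\Phi$. Its image, and hence the image of its continuation to the universal cover of $\mathsf B(\mathbb C)$, has Zariski closure $\mathsf Z_{\mathbb C}$. Thus $\mathsf Z_{\mathbb C}$ is stable under the Zariski closure of the monodromy group.

Fix $(i,j)$ and move $H'_j$ around the dual variety of $S\cap H_i$. Paths can be perturbed to stay in $\mathsf B$, so all vanishing cycles of the triple $(S,H_i,H'_j)$ arise in this way. These loops act on $E_{ij}$ by \eqref{PL}. They act trivially on the other factors, which do not degenerate at a general point of this dual variety. By \eqref{transv} and Lemma \ref{lem:monodromy}, $\mathsf Z$ is therefore stable under the transvections
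\begin{equation}\label{gv}
g_v(u)=u+\lambda(u)\,v,\qquad v\in V^{\dR},
\end{equation}
applied independently in each of the $m^2$ factors.

The spaces $P_{ij}$ are only $\Q_p$-linear, so we pass to the Weil restriction $\mathsf Z'=\mathrm{Res}_{K/\Q_p}\mathsf Z$. The image $\Phi(\mathsf D)$ is Zariski dense in $\mathsf Z'$. Indeed, over $\overline\Q_p$ the variety $\mathsf Z'$ is the product of the conjugates of $\mathsf Z$, and the conjugates of the coordinates on $\mathsf D$ are analytically independent.

\subsubsection{The dimension count}
We regard all de Rham spaces as vector spaces over $\Q_p$, and extend scalars to $\overline\Q_p$. Let $\Omega$ be the variety of tuples $\omega=(\omega_i,\omega_j')$ of linear forms on the spaces $E_i^{\dR}$ and $E_j'^{\,\dR}$, all inducing the same nonzero form on $V^{\dR}$. Then
$$\dim\Omega\leq cm$$
with $c$ independent of $m$. Let $\mathsf I\subset\mathsf Z'\times\Omega$ be the constructible set of pairs $((F_{ij}),\omega)$ such that, for all $i,j$, condition \eqref{gamma} holds and
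\begin{equation}\label{extend}
\text{some linear form on $E_{ij}^{\dR}$ induces $\omega_i,\omega'_j$ and kills $F_{ij}+P_{ij}$.}
\end{equation}

Fix $\omega$, and choose $v\in V^{\dR}$ with $\omega(v)=1$. Suppose that $F_{ij}$ satisfies \eqref{gamma}, and that both $F_{ij}$ and $g_{av}F_{ij}$ satisfy \eqref{extend}, for a scalar $a$. Write
$$\gamma=f+u+u',\qquad f\in F_{ij},\quad u\in E_i^{\dR},\quad u'\in E_j'^{\,\dR}.$$
Condition \eqref{extend} for $F_{ij}$ gives $\omega_i(u)+\omega'_j(u')=0$. Since $\lambda(f)=1$, we also have
$$\gamma=g_{av}(f)+(u-av)+u'.$$
Condition \eqref{extend} for $g_{av}F_{ij}$ then gives $a=0$.

It follows that the transvections \eqref{gv} define an injective map
$$\mathsf I_\omega\times\mathbb A^{m^2}\to\mathsf Z',$$
where $\mathsf I_\omega$ is the fiber of $\mathsf I$ over $\omega$. Hence
$$\dim\mathsf I\leq\dim\mathsf Z'-m^2+cm .$$
For $m>c$, the projection of $\mathsf I$ is not dense in $\mathsf Z'$. We may therefore choose $t\in\mathsf D$ with $\Phi(t)$ outside this projection.

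Set $W=W_t$. Suppose that a linear form $\psi$ on $H^1(K,H_2(\overline W))$ is nonzero on $H^1_f(K,V)=\exp(V^{\dR})$. Composing $\psi$ with the exponentials of $E_i$, $E'_j$ and $E_{ij}$ gives a point of $\Omega$ satisfying \eqref{extend}, by \eqref{exp}. This contradicts the choice of $t$, and proves the proposition. \qed

\section{Torsion cycles}\label{sec:torsion}

In this section $\ell$ is any prime, and $H_i(\overline Z)$ has coefficients in $\Q_\ell$. For $\ell\neq p$, the group $H^1_f$ is the unramified cohomology. It vanishes for unramified representations which are pure of nonzero weight.

\subsection{Bloch's map and nodal curves}

For a proper scheme $a:Z\to\mathrm{Spec}\,K$, consider the finite \'etale homology group
$$H_1(Z,\Z/n)=H^{-1}(Z,a^!\Z/n).$$
Let $NH_1(Z,\Z/n)$ be the subgroup of classes supported on curves. Assume $\dim Z\leq2$. In the niveau spectral sequence \cite{BlO}, no higher differential then reaches this subgroup. By the Merkurjev--Suslin theorem, it is therefore the middle homology of
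$$\bigoplus_{\dim z=2}K_2(K(z))/n\to\bigoplus_{\dim z=1}K(z)^*/n\to\bigoplus_{\dim z=0}\Z/n .$$
Here $Z$ need not be smooth. As in \cite{B}, the rule $(h_z)\mapsto\frac1n\sum\mathrm{div}(h_z)$ defines a surjection $NH_1(Z,\Z/n)\to CH_0(Z)[n]$, compatible with proper pushforward. In the limit we obtain a surjection
$$\tau:NH_1(Z,\Z_\ell)\to T_\ell\,CH_0(Z)$$
from a submodule of $H_1(Z,\Z_\ell)$ onto the Tate module. The target is torsion-free. The map $\tau$ vanishes on the $\Z_\ell$-span of the classes given by constant functions on curves.

A {\it nodal curve over $\cX$} is a scheme $\cN\to\cX$ obtained from a curve over $\cX$ by gluing closures of \'etale points in pairs. We require these closures to be disjoint, and the two members of a pair to lie on different components. The group $CH_0(N)$ is the Picard group of the normalization modulo the differences of glued points. It therefore maps to $CH_1(\cN)$ and to $CH_1(\cX)$.

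\begin{lemma}\label{lem:nodal}
Let $z\in A(\cX)$ be killed by $\ell^j$ and have zero image in $A_\ell(\cX)$. There are a nodal curve $\cN$ over $\cX$ and a class $u\in H_1(N,\Z_\ell)$, such that $z$ and the $\ell^j$-torsion component of $\tau(u)$ have the same image in $CH_1(\cX)$.
\end{lemma}

\begin{proof}
Represent $z$ by a cycle $\sum a_xx$. By assumption,
$$\ell^j\sum a_xx=\sum f_{\alpha*}D_\alpha,\qquad\sum a_xx=\sum f_{\beta*}D_\beta,$$
with $D_\alpha\in R(C_\alpha)$ and $D_\beta\in R_\ell(C_\beta)$. We may assume that each of these divisors has \'etale support. Indeed, for $D=\sum c_iy_i$, Lemma \ref{lem:curve} gives divisors $D_i\sim y_i$ such that all terms in
$$D=\sum c_i(y_i-D_i)+\Big(\sum c_iD_i\Big)$$
have \'etale support. We use a separate copy of the curve for each term.

For every point $x\in X$ which occurs, take a chain of projective lines over the integers of $K(x)$, contracted to $x$, with a smooth section $x_0$. Glue each point $y$ of the supports which lies over $x$ to an \'etale point of the chain with the same residue field. There is room for this if the chain is long enough. On the resulting nodal curve we have
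$$y=[K(y):K(x)]\,x_0\quad\text{in } CH_0(N).$$
So $\zeta=\sum a_xx_0$ is killed by $\ell^j$ and divisible by every power of $\ell$. The groups $CH_0(N)[\ell^i]$ are finite, so $\zeta$ is a component of an element of $T_\ell CH_0(N)$. We lift this element through $\tau$.
\end{proof}

Let $H_2^{\tr}(X)$ be the quotient of $H_2(\overline X)$ by the span of the classes of curves on $\overline X$. It is pure of weight $-2$. By the Lefschetz theorems, this span has dimension $\rho$ and is generated by intersections of divisors. For $\ell=p$ we thus have
\begin{equation}\label{dim}
\dim H^1_f\big(K,H_2^{\tr}(X)\big)=[K:\Q_p]\,\big(h^{1,1}+h^{0,2}-\rho\big).
\end{equation}
By weights, $H_1(\overline X)$ has no Galois invariants and $H^2(K,H_3(\overline X))=0$. The Hochschild--Serre spectral sequence therefore identifies $H_1(X,\Q_\ell)$ with $H^1(K,H_2(\overline X))$. For a nodal curve over $\cX$, pushforward gives a regulator
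$$\reg:H_1(N,\Z_\ell)\to H^1\big(K,H_2^{\tr}(X)\big).$$
We now state the precise form of the main theorem.

\begin{theoremstar}
Let $\cN$ be a nodal curve over $\cX$, and let $u\in H_1(N,\Z_\ell)$. Then $\reg(u)$ lies in $H^1_f(K,H_2^{\tr}(X))$. If $\reg(u)=0$, then $\tau(u)$ has zero image in $T_\ell\,CH_1(\cX)$.
\end{theoremstar}

\subsection{Proof of Theorem 1$^*$}

Both assertions may be checked after a finite unramified extension, the second by taking norms. We may also add disjoint components to $\cN$. By good reduction, $\NS(\overline X)\otimes\Q$ is defined over an unramified extension. We can thus assume that the components of $N$ span the curve classes of $\overline X$, and that one of them is contracted in $X$.

Embed $\cN$ in $\cX\times\PP^M$ with $M\geq3$. By Bertini, we find smooth complete intersections
$$\cN\subset\cS\subset\cT\subset\cX\times\PP^M$$
of relative dimensions two and three. We can assume that divisors defined over $K$ span $\NS(\overline S)\otimes\Q$, and that Proposition \ref{prop:key} applies over $K$. By the weak Lefschetz theorem, $H_2(\overline S)$ surjects onto
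$$H_2(\overline T)=H_2(\overline X)\oplus\Q_\ell(1).$$
The components of $N$ span all the curve classes in this group. Hence we have an exact sequence
\begin{equation}\label{trseq}
V\to H_2^{\tr}(S)\to H_2^{\tr}(X)\to0 .
\end{equation}

Let $\theta\in H_1(S,\Q_\ell)=H^1(K,H_2(\overline S))$ be the image of $u$. Modulo the classes of the components of $\overline N$, it is up to sign the class of an extension pulled back from $H^2(\overline S\setminus\overline N,\Q_\ell(2))$, by \cite[\S9]{J}. Since $\cN\subset\cS$ has relative simple normal crossings, this representation is crystalline for $\ell=p$ and unramified for $\ell\neq p$. Thus $\theta$ maps to $H^1_f(K,H_2^{\tr}(S))$. This gives the first assertion.

Assume now $\reg(u)=0$. By \eqref{trseq} and the exactness of $H^1_f$,
$$\theta=\theta_0+\theta_1,\qquad\theta_0\in H^1\big(K,\NS(\overline S)\otimes\Q_\ell(1)\big),\quad\theta_1\in H^1_f(K,V).$$
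By Kummer theory, $\theta_0$ is a $\Q_\ell$-combination of constant functions on curves in $S$. For $\ell\neq p$ we have $\theta_1=0$, and we set $\cW=\cS$. For $\ell=p$ we take $\cW$ from Proposition \ref{prop:key}, and claim that
\begin{equation}\label{dies}
\theta_1\mapsto0\quad\text{in } H_1(W,\Q_p).
\end{equation}

By Tate duality, $H_1(W,\Q_p)$ is dual to $H^3(W,\Q_p(1))$. Let $\xi$ be a class in the latter group. If $\xi$ vanishes on $\overline W$, it pairs with $\theta_1$ through the image of $\theta_1$ in $H^1(K,H_2(\overline W))$, which is zero. If $\xi$ vanishes on $S$, the pairing is zero as well. It remains to write every $\xi$ as a sum of classes of these two kinds.

Let $\nu$ be the normalization of $W$, and set $\mathcal K=\nu_*\Q_p/\Q_p$. The components of $W$ have good reduction, so their twisted third cohomology has no Galois invariants. Hence $\xi|_{\overline W}$ is the coboundary of a class in $H^2(\overline W,\mathcal K(1))$. The sheaf $\mathcal K$ is supported on the double curves, which are geometrically irreducible, and it is constant away from the triple points. So $H^2(\overline W,\mathcal K(1))$ is spanned by the classes of closed points on the double curves. These classes lift to $H^2(W,\mathcal K(1))$, and the coboundaries of the lifts vanish on $S$. This proves \eqref{dies}.

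For every $\ell$, we conclude that a nonzero multiple of $u$ agrees in $H_1(W,\Z_\ell)$ with a $\Z_\ell$-combination of constant functions on curves. Since $\dim W=2$, the map $\tau$ is defined on $W$, and so $\tau(u)$ vanishes in $T_\ell CH_0(W)$.

Finally, the kernel of $CH_1(\cW)\to CH_0(W)$ is generated by the Picard groups of finitely many smooth projective surfaces over $k$. It is finitely generated, so its Tate module is zero. Thus $\tau(u)$ already vanishes in $T_\ell CH_1(\cW)$. Pushing forward to $\cX$ finishes the proof. \qed

\subsection{Proof of Theorem \ref{main}}

For $\ell=p$, let $\mathsf M\subset H^1_f(K,H_2^{\tr}(X))$ be the set of all classes $\reg(u)$, as $\cN$ varies. Taking disjoint unions shows that $\mathsf M$ is a $\Z_p$-submodule. It is finitely generated, since it lies in the image of $H_1(X,\Z_p)$. By Theorem 1$^*$, the rule $\reg(u)\mapsto\tau(u)$ defines a map $\mathsf M\to T_pCH_1(\cX)$, or equivalently a map
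$$\mathsf M\otimes\Q_p/\Z_p\to CH_1(\cX).$$
Its image $D$ is isomorphic to $(\Q_p/\Z_p)^s$, with $s$ bounded by \eqref{dim}. For $\ell\neq p$ we have $H^1_f=0$, so every $\tau(u)$ vanishes in $T_\ell CH_1(\cX)$.

By Lemma \ref{lem:nodal}, the kernel of
$$A(\cX)_{\tors}\to\bigoplus_\ell A_\ell(\cX)_{\tors}$$
therefore maps into $D$. The target is finite by Proposition \ref{prop:fg}. By Proposition \ref{prop:compare}, $A(\cX)_{\tors}$ surjects onto $CH_1(\cX)_{\tors}$. So $D$ has finite index in $CH_1(\cX)_{\tors}$. Being divisible, it is a direct summand. \qed

\subsection{Proof of Theorem \ref{finite}}

(i) Here $\rho=b_2(X)$, so $CH_1(\cX)_{\tors}$ is finite by Theorem \ref{main}. Specialization identifies $\NS(X)\otimes\Q$ with $\NS(Y)\otimes\Q$. Hence a nonzero multiple of any one-cycle on $Y$ is numerically equivalent to the specialization of a one-cycle on $X$. Specializations vanish in $CH_1(\cX)$, as they are divisors of a uniformizer. By \eqref{N}, the group $I$ is therefore torsion. We conclude by \eqref{torsseq}.

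(ii) The idempotent $e$ acts on \eqref{torsseq}. In homology it projects onto the tensor product of the reduced homologies of the factors, which lives in degrees at least $r\geq3$. So $e$ vanishes on the second homology of both fibers. By \eqref{N}, the group $eI$ is torsion, and $e(I\otimes\Q/\Z)=0$.

Moreover, $e$ is an integral combination of endomorphisms of $\cX$. These act on nodal curves over $\cX$ by composition, compatibly with $\reg$ and $\tau$. Since $e\,\mathsf M=0$, we have $eD=0$. Thus $e\,CH_1(\cX)_{\tors}$ is finite, and by \eqref{torsseq} so is $e\,CH_0(X)_{\tors}$. \qed

\end{document}
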